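\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}

\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\ZZ{{\mathbb Z}}
\def\ii{{\bf i}}
\def\jj{{\bf j}}
\def\kk{{\bf k}}
\def\diam{\operatorname{diam}}
\def\dist{\operatorname{dist}}
\def\Fr{\operatorname{Fr}}
\def\II{\operatorname{II}}

\begin{document}
\title[Flat Surfaces in the Three-Sphere]{The Extrinsic Diameter of Flat Surfaces in the Three-Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every flat torus that is isometrically immersed in the unit $3$-sphere contains a pair of antipodal points. This proves the diameter conjecture arising from the work of Enomoto, Kitagawa and Weiner. Consequently a Clifford torus has only one isometric immersion into the $3$-sphere, up to congruence. The theorem is deduced from a local estimate: an immersed flat disc of radius $R$ has extrinsic diameter at least $\pi-CR^{-1/4}$. In particular every complete flat surface has extrinsic diameter $\pi$.
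\end{abstract}

\maketitle

A \emph{flat surface} in the unit sphere $S^3$ is a smooth isometric immersion $f:M\to S^3$ of a connected surface with Gauss curvature zero. Its \emph{extrinsic diameter}, $\diam f$, is the diameter of $f(M)$ in the spherical metric. This is at most $\pi$. When $M$ is compact, it equals $\pi$ if and only if $f(M)$ contains two antipodal points.

The basic examples are the \emph{Clifford tori}
$$\{(z_1,z_2)\in\CC^2:\ |z_1|=r_1,\ |z_2|=r_2\},\qquad r_1,r_2>0,\quad r_1^2+r_2^2=1.$$
There are many others. Bianchi \cite{Bi} showed that a flat surface is locally the product, in the group of unit quaternions, of two of its asymptotic curves. Kitagawa \cite{K1} proved that on a torus these curves are closed, and used this to construct all flat tori; see also Weiner \cite{W}. They depend on two periodic functions of one variable, and in general they are neither embedded nor invariant under the antipodal map.

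A Clifford torus cannot be bent isometrically \cite{K2}. This leaves the question of whether its metric has a second isometric immersion, far from the first. In 1996 Enomoto, Kitagawa and Weiner \cite{EKW} showed that such an immersion would have extrinsic diameter less than $\pi$. The \emph{diameter conjecture} is that this never happens: every immersed flat torus in $S^3$ has extrinsic diameter $\pi$; see \cite{KU}. We prove the conjecture, and show that it does not depend on compactness.

\section{Summary of results}

The main result concerns large discs. No bound on the second fundamental form is assumed.

\begin{theorem}\label{main}
There is a universal constant $C$ such that every isometric immersion $f$ of an open Euclidean disc of radius $R$ into $S^3$ satisfies
$$\diam f\ \ge\ \pi-CR^{-1/4}.$$
\end{theorem}

The universal cover of a complete flat surface contains discs of every radius. Hence:

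\begin{theorem}[Diameter conjecture]\label{diameter}
Every complete flat surface in $S^3$ has extrinsic diameter $\pi$. Every immersed flat torus in $S^3$ contains a pair of antipodal points.
\end{theorem}

The earlier results known to us are for tori, and each has an additional hypothesis. Kitagawa \cite{K3} proved that an \emph{embedded} flat torus is invariant under the antipodal map; see also Dadok and Sha \cite{DS}. Kitagawa and Umehara \cite{KU} proved the conjecture when the mean curvature does not change sign. Enomoto, Kitagawa and Umehara \cite{EKU} proved it under a topological condition on the Hopf projections of the asymptotic curves. It matters that $f$ is an immersion: a flat torus with wave-front singularities and extrinsic diameter less than $\pi$ is given in \cite{KU}.

Combining (\ref{diameter}) with the argument of \cite{EKW} settles the rigidity question.

\begin{theorem}[Rigidity]\label{rigid}
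Suppose $M$ is a flat torus and $f:M\to S^3$ is an isometric immersion. Then the intrinsic diameter of $M$ is at least $\pi$, with equality if and only if $f$ is congruent to the inclusion of a Clifford torus. In particular, every isometric immersion of a Clifford torus into $S^3$ is the restriction of an isometry of $S^3$.
\end{theorem}

In \cite{KU} the conjecture is translated into a statement about double tangencies of spherical curves. Write $T^1S^2$ for the unit tangent bundle of $S^2$. The \emph{tangent lift} $\widehat\gamma$ of a regular curve $\gamma$ in $S^2$ is the path in $T^1S^2$ traced by its unit tangent vector.

\begin{corollary}\label{bitangent}
Suppose $\gamma_1,\gamma_2:\RR\to S^2$ are smooth periodic regular curves whose geodesic curvatures satisfy $\min k_1>\max k_2$. Then, after rotating $\gamma_2$, there are $s,s',t,t'\in\RR$ with
$$\widehat\gamma_1(s)=\widehat\gamma_2(t),\qquad \widehat\gamma_1(s')=\widehat\gamma_2(t'),$$
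such that the path $\widehat\gamma_1$ from $s$ to $s'$ is not homotopic, relative to its endpoints, to the path $\widehat\gamma_2$ from $t$ to $t'$.
\end{corollary}

Here is the idea of the proof for a torus. Write $f(s,t)=a(s)b(t)$, and form the two \emph{difference sets}
$$A=\{a(s)^{-1}a(s')\},\qquad B=\{b(t')b(t)^{-1}\}.$$
Antipodal points exist if and only if $A$ meets $-B$. The velocities of $a$ and $b$, translated to the identity, trace arcs in one circle of imaginary quaternions. One of these arcs, say that of $b$, is shorter than a quarter of the circle. This forces $-B$ to contain a point $e$ of that arc. On the other hand, the linking number of $a$ with its translate $ag$ has different values at $g=-1$ and $g=e$, unless one of these points is already in $A$. Since $-B$ is path-connected and contains both points, it meets $A$.

Section 2 sets up the difference sets. In Section 3 we find the point $e$, and in Section 4 we compare the two linking numbers. In Section 5 a long asymptotic arc is replaced by a nearby closed curve, and this gives (\ref{main}). The applications (\ref{rigid}) and (\ref{bitangent}) are in Section 6. Two computations are postponed to an appendix.

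Several ingredients have appeared before. Linking of asymptotic curves is used for embedded tori in \cite{K3,DS}. Simple loops of the Hopf projection are used in \cite{KU}, where they are called \emph{shells}. The inequalities in (\ref{firstzero}) are a form of the description of convex spherical arcs by a Bruhat cell, for which see \cite{Sal}. We do not know the best exponent in (\ref{main}), and we do not treat flat $n$-tori in $S^{2n-1}$ for $n\ge3$.

\section{The Difference Sets}

Throughout, $S^3$ is the group of unit quaternions and $S^2$ is the set of imaginary unit quaternions. Left and right multiplication by elements of $S^3$ are isometries. Except in the definition of $\diam$, or where we say otherwise, distances are measured with the Euclidean norm of $\RR^4$. Define
$$E(\theta)=\cos\theta\ \ii+\sin\theta\ \jj.$$
Conjugation by $e^{\phi\kk/2}$ fixes $1$ and $\kk$, and sends $E(\theta)$ to $E(\theta+\phi)$. We call this \emph{rotating the axes}.

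\begin{definition}\label{pairdef}
A {\em Bianchi pair} consists of smooth curves $a,b$ in $S^3$, each defined on an interval, such that
$$a'=a\,E(\alpha),\qquad b'=E(\beta)\,b$$
for smooth real functions $\alpha,\beta$ that satisfy
\begin{equation}\label{angles}
0<\alpha(s)-\beta(t)<\pi\qquad\text{for all }s,t.
\end{equation}
\end{definition}

The following is classical; see \cite{Bi}, \cite[Chapter 7]{Sp} and \cite{K1}. We need it on a square of definite size, so a proof is included in the appendix.

\begin{proposition}\label{bianchi}
(a) If $a,b$ is a Bianchi pair then $(s,t)\mapsto a(s)b(t)$ is a flat surface. With $\omega=\alpha(s)-\beta(t)$, its fundamental forms are
\begin{equation}\label{forms}
\operatorname{I}=ds^2+2\cos\omega\,ds\,dt+dt^2,\qquad \II=\pm2\sin\omega\,ds\,dt.
\end{equation}

(b) Suppose $D\subset\RR^2$ is the open disc with center $0$ and radius $R\le\infty$, and $f:D\to S^3$ is an isometric immersion. Let $Q=(-R/2,R/2)^2$. After composing $f$ with an isometry of $S^3$, there are a Bianchi pair $a,b$ and a local diffeomorphism $\psi:Q\to D$ with $\psi(0)=0$ and
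$$f(\psi(s,t))=a(s)b(t).$$
\end{proposition}

\begin{definition}
The {\em difference sets} of curves $a$ and $b$ in $S^3$ are
$$A(a)=\{a(s)^{-1}a(s')\},\qquad B(b)=\{b(t')b(t)^{-1}\},$$
where the parameters range independently over the domains of the curves.
\end{definition}

Each difference set is path-connected, contains $1$, and is preserved by $q\mapsto q^{-1}$. Multiplying on the left by $a(s)^{-1}$ and on the right by $b(t')^{-1}$ gives
\begin{equation}\label{distance}
|a(s')b(t')+a(s)b(t)|=|a(s)^{-1}a(s')+b(t)b(t')^{-1}|.
\end{equation}
Thus the distance from the surface to its antipodal image is $\dist(A(a),-B(b))$.

There is a symmetry that exchanges the two curves. Quaternion conjugation is an isometry of $S^3$ that commutes with the antipodal map. It sends $a(s)b(t)$ to $\overline{b(t)}\ \overline{a(s)}$. The curves $t\mapsto\overline{b(t)}$ and $s\mapsto\overline{a(-s)}$ are a Bianchi pair, with angle functions $\beta(t)+\pi$ and $\alpha(-s)$.

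If the domains are compact, then (\ref{angles}) implies that the lengths of the images of $\alpha$ and $\beta$ have sum less than $\pi$. So, after using this symmetry if necessary, \emph{the image of $\beta$ has length less than $\pi/2$}.

\section{Half-turns}

A unit quaternion with real part zero acts on $S^2$ by a half-turn. In this section we show that $B(b)$ contains a half-turn whose axis is close to one of the vectors $E(\beta(t))$. This plays the role of a double normal of a convex curve, and it is found by a similar argument: a bounded function must have a small derivative somewhere.

Suppose $b:[0,T]\to S^3$ is smooth, $T>\pi$, and
$$b'=(\lambda\ii+\mu\jj)\,b,\qquad \lambda>0,\quad\mu>0,\quad\lambda^2+\mu^2=1.$$
Define real functions $w,x,y,z,u,v$ of $(t,\tau)$ by
$$b(\tau)b(t)^{-1}=w+x\ii+y\jj+z\kk,\qquad u=xy+wz,\qquad v=xy-wz.$$
Subscripts denote partial derivatives. The next lemma is verified in the appendix.

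\begin{lemma}\label{derivatives}
With $\lambda,\mu$ evaluated at $\tau$,
\begin{equation}\label{dtau}
w_\tau=-\lambda x-\mu y,\quad x_\tau=\lambda w+\mu z,\quad y_\tau=\mu w-\lambda z,\quad z_\tau=\lambda y-\mu x.
\end{equation}
Moreover, where $w\ne0$,
\begin{equation}\label{duv}
u_\tau=\frac{2\lambda}{w}\left(y(w^2+x^2)-xu\right),\qquad
v_\tau=\frac{2\mu}{w}\left(x(w^2+y^2)-yv\right),
\end{equation}
\begin{equation}\label{darctan}
\left(\arctan\frac xw+\arctan\frac yw\right)_\tau=\lambda+\mu+\frac{\mu u}{w^2+x^2}+\frac{\lambda v}{w^2+y^2}.
\end{equation}
With $\lambda,\mu$ evaluated at $t$,
\begin{equation}\label{dt}
w_t=\lambda x+\mu y,\qquad x_t=-\lambda w+\mu z,\qquad y_t=-\mu w-\lambda z.
\end{equation}
\end{lemma}

\begin{lemma}\label{firstzero}
For each $t\in[0,T-\pi]$, the function $w(t,\cdot)$ has a first zero $\sigma(t)$ after $t$, and $\sigma(t)\le t+\pi$. At $(t,\sigma(t))$ the numbers $x,y$ are non-negative and are not both zero. The function $\sigma$ is smooth and $\sigma'>0$.
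\end{lemma}

\begin{proof}
Fix $t$. At $\tau=t$ we have $w=1$ and $x=y=z=0$. Set $h=\tau-t$. By (\ref{dtau})
$$x=\lambda(t)h+O(h^2),\qquad y=\mu(t)h+O(h^2),\qquad z=O(h^3).$$
Hence $x,y,u,v$ are all positive for small $h>0$.

{\bf Claim:} they remain positive as long as $w$ does. Otherwise let $\tau_1>t$ be the first time one of them vanishes, where $w>0$ on $[t,\tau_1]$. By (\ref{duv}) there is a constant $K$ with $u_\tau\ge-Ku$ and $v_\tau\ge-Kv$ on $[t,\tau_1]$. So $e^{K\tau}u$ and $e^{K\tau}v$ are non-decreasing, and $u,v>0$ at $\tau_1$. Then $2xy=u+v>0$ at $\tau_1$ also. This contradiction proves the claim.

Suppose $w>0$ on $[t,t+\pi]$. By the claim and (\ref{darctan}), the sum $\arctan(x/w)+\arctan(y/w)$ has derivative at least $\lambda+\mu\ge1$. It starts at $0$ and is always less than $\pi$, which is impossible. Thus $\sigma(t)$ exists, and $x,y\ge0$ there.

If $x=y=0$ at $\sigma(t)$ then $z=\pm1$, so $x_\tau=\mu z$ and $y_\tau=-\lambda z$ are non-zero with opposite signs. Then one of $x,y$ is negative just before $\sigma(t)$, contrary to the claim.

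It now follows from (\ref{dtau}) and (\ref{dt}) that $w_\tau<0$ and $w_t>0$ at $(t,\sigma(t))$. By the implicit function theorem this zero varies smoothly with $t$. It remains the first zero, because $w(t,\cdot)$ is positive on $[t,\sigma(t))$. Finally $\sigma'=-w_t/w_\tau>0$.
\end{proof}

\begin{proposition}\label{halfturn}
Suppose $b:[0,T]\to S^3$ satisfies $b'=E(\beta)b$, where $T>\pi$ and $\beta$ is smooth with image an interval $J$ of length less than $\pi/2$. Then $B(b)$ contains an imaginary quaternion
$$q=\sqrt{1-z^2}\ E(\phi)+z\kk\qquad\text{with}\quad \phi\in J,\quad |z|\le\frac2{T-\pi}.$$
\end{proposition}

\begin{proof}
Rotate the axes so that $J\subset(0,\pi/2)$. Then (\ref{firstzero}) applies. Define $g(t)=(x-y)(t,\sigma(t))$ for $t\in[0,T-\pi]$. Since $0\le x,y\le1$, we have $|g|\le1$. Using $w=0$ in (\ref{dtau}) and (\ref{dt}) gives
$$g'(t)=z\cdot\Big[(\lambda+\mu)(t)+\sigma'(t)\,(\lambda+\mu)(\sigma(t))\Big].$$
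The factor in brackets is at least $1$. By the mean value theorem there is $t$ with $|g'(t)|\le2/(T-\pi)$. For this $t$ set $q=b(\sigma(t))b(t)^{-1}$. Then $q$ is imaginary and $z$ satisfies the required bound.

By (\ref{firstzero}), $x\ii+y\jj$ is a positive multiple of $E(\phi)$ for some $\phi\in[0,\pi/2]$. Rotating the axes does not change $w$, so it does not change $\sigma(t)$. Hence (\ref{firstzero}) shows that $E(\phi)$ lies in \emph{every} closed quarter-circle whose interior contains $E(J)$. The intersection of these quarter-circles is $E(J)$, thus $\phi\in J$.
\end{proof}

\section{Linking numbers}

\begin{definition}
A smooth curve $a$ in $S^3$ is a {\em frame curve} if
$$a^{-1}a'=\lambda\ii+\mu\jj$$
for real functions $\lambda,\mu$ with $\mu>0$.
\end{definition}

In this definition $\lambda$ may have either sign, and the curve need not have unit speed. The name is explained as follows. The map
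$$\Fr:S^3\to T^1S^2,\qquad \Fr(q)=(q\ii q^{-1},\,-q\kk q^{-1})$$
is the universal cover, and its deck transformation is $q\mapsto-q$. The element $\Fr(qe^{\theta\ii})$ is obtained from $\Fr(q)$ by keeping the base point fixed and turning the tangent vector through the angle $2\theta$. In particular, one circuit of a fiber of $T^1S^2$ lifts to a path from $q$ to $-q$.

If $a^{-1}a'=\lambda\ii+\mu\jj+\nu\kk$, then the \emph{Hopf projection} $c=a\ii a^{-1}$ has derivative
\begin{equation}\label{hopf}
c'=a\,(2\nu\jj-2\mu\kk)\,a^{-1}.
\end{equation}
Thus $a$ is a frame curve if and only if $c$ is regular and $\Fr\circ\, a=\widehat c$. In that case $|c'|=2\mu$.

\begin{lemma}\label{loop}
If $a$ is a closed frame curve then $e^{\theta\ii}\in A(a)$ for some $\theta\in[\pi/2,\pi]$.
\end{lemma}

\begin{proof}
Regard $a$ as a periodic map on $\RR$. Its Hopf projection $c$ is a periodic immersion, so there are $s<s'$ with $c(s)=c(s')$ and $s'-s$ minimal. Then $c|[s,s']$ is a simple loop with at most one corner. Let $\delta\in[-\pi,\pi]$ be an angle that turns $\widehat c(s')$ to $\widehat c(s)$. Then
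$$a(s')\,e^{\delta\ii/2}=\pm a(s).$$
If $|\delta|=\pi$ then $a(s)^{-1}a(s')=\pm\ii$. Since $A(a)$ is preserved by inversion, it contains $\ii=e^{\pi\ii/2}$.

Otherwise $\delta$ is the exterior angle at the corner. Project stereographically from a point that is not on the loop. By the theorem of turning tangents \cite[Section 4-5]{dC}, the tangent of a simple plane loop turns through $\pm2\pi$ when the exterior angle is included. So $\widehat c\,|[s,s']$, followed by the turn through $\delta$, is homotopic to one circuit of a fiber. Hence the sign above is negative, and
$$a(s)^{-1}a(s')=e^{(\pi-\delta/2)\ii}.$$
Either this element or its inverse has the required form.
\end{proof}

\begin{proposition}\label{barrier}
If $a$ is a closed frame curve then every path in $S^3$ from $-1$ to $\ii$ meets $A(a)$.
\end{proposition}

\begin{proof}
Set $A=A(a)$. The closed curves $a$ and $ag$ are disjoint if and only if $g\notin A$. For such $g$, let $\ell(g)$ be their linking number. This is the linking number of two disjoint $1$-cycles, so it does not require $a$ to be embedded. It is a locally constant function on $S^3\setminus A$.

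Suppose some path from $-1$ to $\ii$ misses $A$. Then $-1,\ii\notin A$ and $\ell(-1)=\ell(\ii)$. Consider the singular annulus
$$H(s,\theta)=a(s)e^{\theta\ii},\qquad \pi/2\le\theta\le\pi.$$
Its boundary curves are $a\ii$ and $-a$, and they are disjoint from $a$. Its algebraic intersection number with $a$ is therefore $\pm(\ell(-1)-\ell(\ii))=0$.

We compute this number directly. At an intersection, $a(s)e^{\theta\ii}=a(s')$ with $\pi/2<\theta<\pi$. Left-translate the three tangent vectors to the identity:
\begin{align*}
H^{-1}H_\theta&=\ii,\\
a(s')^{-1}a'(s')&=\lambda(s')\,\ii+\mu(s')\,\jj,\\
H^{-1}H_s&=\lambda(s)\,\ii+\mu(s)(\cos2\theta\ \jj-\sin2\theta\ \kk).
\end{align*}
Their determinant is $-\mu(s)\mu(s')\sin2\theta$, which is positive. Thus all the intersections are transverse and have the same sign. By (\ref{loop}) there is at least one. So the intersection number is not zero, which is a contradiction.
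\end{proof}

\section{The Diameter}

An asymptotic curve in a disc need not be closed. However, a long one nearly returns to some point that it has already visited, and it can then be closed up without moving it far. In this section $O(\epsilon)$ denotes a quantity bounded by a universal multiple of $\epsilon$.

\begin{lemma}\label{closing}
There are universal constants $C_0,\epsilon_0>0$ with the following property. Suppose $0<\epsilon<\epsilon_0$ and $T\ge C_0\epsilon^{-4}$, and $a:[0,T]\to S^3$ is a frame curve with $\mu\ge\epsilon/2$. Then there is a closed frame curve, every point of which is within $O(\epsilon)$ of the image of $a$.
\end{lemma}

\begin{proof}
There are at least $C_0\epsilon^{-3}$ multiples of $1/\epsilon$ in $[0,T]$. If $C_0$ is large, comparing volumes shows that two of them, $s_0<s_1$, have images at spherical distance at most $\epsilon$. Thus
$$a(s_0)=e^{\xi}a(s_1),\qquad \xi\text{ imaginary},\quad|\xi|\le\epsilon,\quad s_1-s_0\ge1/\epsilon.$$
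Choose a smooth function $\chi:[s_0,s_1]\to[0,1]$ that is $0$ near $s_0$ and $1$ near $s_1$, with $|\chi'|\le2\epsilon$. Let $c=a\ii a^{-1}$ and $r=e^{\chi\xi}$, and define $c_1=rcr^{-1}$. Then
$$c_1'=r\,\big(c'+\chi'\cdot(\xi c-c\xi)\big)\,r^{-1}.$$
The first summand has length $2\mu\ge\epsilon$, and the second has length at most $4\epsilon^2$. Also $|r-1|\le\epsilon$. So for small $\epsilon_0$ the curve $c_1$ is regular, and $\widehat c_1$ is pointwise within $O(\epsilon)$ of $\widehat c=\Fr\circ\, a$.

Since $\Fr$ is a covering map, $\widehat c_1$ has a unique lift $a_1$ that is pointwise within $O(\epsilon)$ of $a$. This lift equals $a$ near $s_0$, and equals $e^{\xi}a$ near $s_1$. Hence $a_1(s_1)=a_1(s_0)$.

It follows that $c_1$, parameterized by arc length, is a closed regular $C^1$ curve whose tangent lift has a closed lift to $S^3$. Approximate it in the $C^1$ topology by a smooth closed regular curve $c_2$. If the approximation is close enough, then $\widehat c_2$ has a closed lift within $\epsilon$ of $a_1$. By (\ref{hopf}) this lift is a frame curve.
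\end{proof}

\begin{proposition}\label{close}
There are universal constants $C_1,\epsilon_1>0$ such that if $0<\epsilon<\epsilon_1$, and $a,b$ is a Bianchi pair defined on compact intervals of length $T\ge C_1\epsilon^{-4}$, then
$$\dist(A(a),-B(b))=O(\epsilon).$$
\end{proposition}

\begin{proof}
Choose the constants so that $\epsilon<\min(\epsilon_0,1)$ and $T\ge\max(C_0\epsilon^{-4},\,\pi+2/\epsilon)$. By the symmetry in Section 2, we may assume the image $J$ of $\beta$ has length less than $\pi/2$. Translate the parameters so that both domains are $[0,T]$. Set $A=A(a)$ and $B=B(b)$.

{\bf Case 1:} $J$ has length at most $2\epsilon$. Let $Y$ be the value of $E$ at the midpoint of $J$. Then $|E(\beta)-Y|\le\epsilon$, so the derivative of $e^{-tY}b(t)b(0)^{-1}$ has norm at most $\epsilon$. Hence $b(\pi)b(0)^{-1}$ is within $\pi\epsilon$ of $e^{\pi Y}=-1$. Since $1\in A$, it follows that $\dist(A,-B)\le\pi\epsilon$.

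{\bf Case 2:} $J$ has length more than $2\epsilon$. By (\ref{halfturn}) there is an imaginary $q\in B$ within $2\epsilon$ of $E(\phi)$ for some $\phi\in J$. Since $q$ is imaginary, $-q=q^{-1}\in B$. Thus $q\in-B$.

Choose $\phi_1\in J$ with $|\phi_1-\phi|\le\epsilon$, at distance at least $\epsilon$ from both endpoints of $J$. Rotate the axes so that $\phi_1=0$. Then
$$|q-\ii|\le3\epsilon,\qquad[-\epsilon,\epsilon]\subset J.$$
By (\ref{angles}) we have $\epsilon<\alpha(s)<\pi-\epsilon$ for all $s$. Hence $a$ is a frame curve with $\mu=\sin\alpha\ge\epsilon/2$. Let $a_*$ be the closed frame curve given by (\ref{closing}). Every point of $A(a_*)$ is within $O(\epsilon)$ of $A$.

The set $-B$ is path-connected and contains $-1$ and $q$. Follow a path in $-B$ from $-1$ to $q$, and then the shortest arc from $q$ to $\ii$. The resulting path stays within $3\epsilon$ of $-B$. By (\ref{barrier}) it meets $A(a_*)$. Therefore $\dist(A,-B)=O(\epsilon)$.
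\end{proof}

\begin{proof}[Proof of Theorem (\ref{main})]
By (\ref{bianchi}) the image of $f$ contains, up to congruence, the product of a Bianchi pair defined on compact intervals of length $T=R/2$. Set $\epsilon=(C_1/T)^{1/4}$. If $\epsilon<\epsilon_1$, then (\ref{close}) and (\ref{distance}) give points $p,p'$ with $|f(p)+f(p')|=O(\epsilon)$. The spherical distance from $f(p)$ to $f(p')$ is then at least $\pi-O(\epsilon)$, as required. If $\epsilon\ge\epsilon_1$ then $R$ is bounded by a universal constant, and the inequality holds trivially for large $C$.
\end{proof}

\section{Clifford Tori and Spherical Curves}

For a Clifford metric, the passage from antipodal points to rigidity is the theorem of \cite{EKW}. The argument is short, and we give it for an arbitrary flat torus.

\begin{proof}[Proof of Theorem (\ref{rigid})]
By (\ref{diameter}) there are $p,p'\in M$ with $f(p')=-f(p)$. Since $f$ does not increase distance, the intrinsic diameter of $M$ is at least $\pi$. A Clifford torus has intrinsic diameter $\pi(r_1^2+r_2^2)^{1/2}=\pi$.

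Conversely, suppose the intrinsic diameter is $\pi$. Write $M=\RR^2/\Lambda$, with $0$ covering $p$, and regard $f$ as a map on $\RR^2$. Let $P$ be the coset of $\Lambda$ that covers $p'$. The distance from $0$ to $P$ is $\pi$, and no point of $\RR^2$ is farther from $P$. So $0$ is a vertex of the Voronoi tessellation of $P$, and at least three points of $P$ have norm $\pi$.

The segment from $0$ to such a point is mapped to a curve of length $\pi$ with antipodal endpoints, hence to a great semicircle. In particular its direction is asymptotic. There are only two asymptotic lines at $0$, so two of the three points are opposite. Call the three points $m,-m,n$. Since $P$ is a coset, it also contains $m+(-m)-n=-n$.

The points $\pm m,\pm n$ are the vertices of a rectangle that contains no other point of $P$. This rectangle is therefore a fundamental domain for $\Lambda$. In suitable orthonormal coordinates
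$$\Lambda=2\pi r_1\ZZ\oplus2\pi r_2\ZZ,\qquad m=\pi(r_1,r_2),\qquad n=\pi(r_1,-r_2),\qquad r_1^2+r_2^2=1.$$

The lines $\RR m$ and $\RR n$ are unions of $\Lambda$-translates of the four segments from $0$ to $\pm m,\pm n$. So they are asymptotic curves, and their images are great circles. Apply (\ref{bianchi})(b) with $R=\infty$. The two coordinate axes are the asymptotic curves through $0$, so $a$ and $b$ are great circles with unit speed. Now
$$a''+a=\alpha'\,a\,E(\alpha+\pi/2),\qquad b''+b=\beta'\,E(\beta+\pi/2)\,b,$$
thus $\alpha$ and $\beta$ are constant. Both forms in (\ref{forms}) then have constant coefficients. Hence $\psi$ is a linear isomorphism, and the second fundamental form of $f$ is constant. It has determinant $-1$, and $m$ and $n$ are null vectors, so
$$\II=\pm\big((r_2/r_1)\,dx_1^2-(r_1/r_2)\,dx_2^2\big).$$
This is the second fundamental form of the Clifford embedding $(r_1e^{ix_1/r_1},r_2e^{ix_2/r_2})$. By the fundamental theorem of surface theory, $f$ is the composition of this embedding with an isometry of $S^3$.
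\end{proof}

\begin{proof}[Proof of (\ref{bitangent})]
For $n=1,2$ lift $\widehat\gamma_n$ to a frame curve $a_n$, and reparameterize it to have unit speed. It is periodic, and $a_n^{-1}a_n'=E(\theta_n)$ with $0<\theta_n<\pi$. Differentiating the unit tangent $-a_n\kk a_n^{-1}$ shows that $k_n=\cot\theta_n$. Hence $\theta_1(s)<\theta_2(t)$ for all $s,t$.

It follows that $a_1$ and $a_2^{-1}$ are a Bianchi pair with $\alpha=\theta_1$ and $\beta=\theta_2-\pi$. By (\ref{bianchi})(a) their product is a flat torus. So by (\ref{diameter}) there are $s,s',t,t'$ and $g\in S^3$ with
$$a_1(s)=g\,a_2(t),\qquad a_1(s')=-g\,a_2(t').$$
Replace $\gamma_2$ by $g\gamma_2g^{-1}$, which has frame curve $ga_2$. The two paths in $T^1S^2$ now have the same endpoints. Their lifts to $S^3$ start at the same point and end at antipodal points, so the paths are not homotopic.
\end{proof}

\section{Appendix: two computations}

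\begin{proof}[Proof of (\ref{bianchi})]
(a) Set $X=E(\alpha(s))$, $Y=E(\beta(t))$ and $F=ab$. Then $F_s=aXb$ and $F_t=aYb$. This gives the first fundamental form, which is non-degenerate by (\ref{angles}). The vector $a\kk b$ is a unit normal. Moreover
$$F_{ss}=a(X'-1)b,\qquad F_{tt}=a(Y'-1)b,\qquad F_{st}=aXYb=-a(\cos\omega+\sin\omega\ \kk)b.$$
Since $X'$ and $Y'$ are in the span of $\ii$ and $\jj$, this gives the second fundamental form. Then $\det\II=-\det\operatorname{I}$, so the surface is flat by the Gauss equation.

(b) The Gauss equation gives $\det\II=-\det\operatorname{I}$. Since $D$ is simply connected, there are pointwise independent unit vector fields $U,V$ on $D$ in the asymptotic directions.

We claim that $U$ and $V$ commute. Choose local coordinates $s,t$ whose coordinate vector fields are positive multiples of $U$ and $V$. Then $\II=\pm2W\,ds\,dt$ where $W=(\det\operatorname{I})^{1/2}$. One of the Codazzi equations, and the formula for the derivative of the area element, are respectively
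$$W_s=(\Gamma_{11}^1-\Gamma_{12}^2)\,W,\qquad W_s=(\Gamma_{11}^1+\Gamma_{12}^2)\,W.$$
Thus $\Gamma^2_{12}=0$, and in the same way $\Gamma^1_{12}=0$. It follows that $|\partial_s|$ does not depend on $t$, and $|\partial_t|$ does not depend on $s$. After reparameterizing $s$ and $t$ separately, $U=\partial_s$ and $V=\partial_t$. This proves the claim.

Let $\psi(s,t)$ be the result of flowing from $0$ along $V$ for time $t$, and then along $U$ for time $s$. The flows have unit speed, so $\psi$ is defined on $Q$. Since the vector fields commute, $\psi_s=U$ and $\psi_t=V$. Thus $\psi$ is a local diffeomorphism, and $f\circ\psi$ has fundamental forms (\ref{forms}), where $\omega\in(0,\pi)$ is the angle between $U$ and $V$.

The curvature of this metric is $-\omega_{st}/\sin\omega$, and it is zero. Hence $\omega=\alpha(s)-\beta(t)$ for some smooth functions $\alpha$ and $\beta$. Solve the equations in (\ref{pairdef}) to obtain $a$ and $b$. By (a), the surfaces $f\circ\psi$ and $ab$ have the same fundamental forms for a suitable choice of normal, so they are congruent.
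\end{proof}

\begin{proof}[Proof of (\ref{derivatives})]
Set $q=b(\tau)b(t)^{-1}$ and $Y=\lambda\ii+\mu\jj$. Then $q_\tau=Y(\tau)q$ and $q_t=-qY(t)$. Equations (\ref{dtau}) and (\ref{dt}) follow from
\begin{align*}
Yq&=-(\lambda x+\mu y)+(\lambda w+\mu z)\ii+(\mu w-\lambda z)\jj+(\lambda y-\mu x)\kk,\\
qY&=-(\lambda x+\mu y)+(\lambda w-\mu z)\ii+(\mu w+\lambda z)\jj+(\mu x-\lambda y)\kk.
\end{align*}
By (\ref{dtau})
$$(xy)_\tau=\lambda(wy-xz)+\mu(wx+yz),\qquad (wz)_\tau=\lambda(wy-xz)-\mu(wx+yz).$$
Thus $u_\tau=2\lambda(wy-xz)$ and $v_\tau=2\mu(wx+yz)$. Now (\ref{duv}) follows from the identities
$$w(wy-xz)=y(w^2+x^2)-xu,\qquad w(wx+yz)=x(w^2+y^2)-yv.$$
Finally
$$wx_\tau-xw_\tau=\lambda(w^2+x^2)+\mu u,\qquad wy_\tau-yw_\tau=\mu(w^2+y^2)+\lambda v.$$
Dividing by $w^2+x^2$ and $w^2+y^2$ respectively, and adding, gives (\ref{darctan}).
\end{proof}

\end{document}
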